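\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\bf #1.} }
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}_{0,n}}
\newcommand{\Hb}{\overline{H}{}^{o}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\pagestyle{plain}

\title{Finite Groups with Unirational Hurwitz Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all moduli spaces of $G$-covers of the projective line are unirational if and only if $G$ is abelian or has order at most eight. Every other finite group has moduli spaces of covers that are of general type.
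\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite group. A {\em $G$-cover} of the line is a smooth, connected, complex projective curve $Y$ with a faithful $G$-action and an identification $Y/G=\PP^1$. By a {\em Hurwitz space of $G$} we mean an irreducible component of the moduli space of $G$-covers with $n\geq 3$ branch points, taken up to automorphisms of $\PP^1$. The branch points are not ordered. Riemann's existence theorem describes these covers topologically, but does not supply their equations. Equations for the general cover can depend on free parameters only if the Hurwitz space is unirational.

For abelian groups there is no obstacle. Pardini \cite{pardini} builds a cover from line bundles and branch divisors subject to linear equivalences. On $\PP^1$ these are conditions on degrees alone, so every Hurwitz space of an abelian group is unirational.

Easton \cite{easton} developed a parallel theory for $S_3$, and suggested that the general nonabelian case might be intractable. There are also structure theorems for covers of degree at most five \cite{miranda,ce} and for dihedral covers \cite{cp}. Spaces of simply branched covers are unirational in degree at most five, and Geiss \cite{geiss} proved the same for many genera in degree six. In the other direction, Tonini \cite{tonini} showed that the stack of all flat $G$-covers is reducible whenever $G$ is nonabelian, $S_3$ included. Farkas and Mullane \cite{fm} showed that the stack of simple covers of degree at least three and genus at least two has big canonical class once the branch points are ordered. Similarly, spaces of hyperelliptic curves become of general type when enough points are marked \cite{schwarz,bm}. None of these results decides for which groups the covers themselves can always be parameterized.

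We settle this question. The precise statement is Theorem \ref{main}; in short, it reads as follows.

\tpoint{Main Theorem}{\em All Hurwitz spaces of a finite group $G$ are unirational if and only if $G$ is abelian, $S_3$, dihedral of order $8$, or quaternion of order $8$. Every other finite group has Hurwitz spaces of general type, of arbitrarily large dimension.}

\medskip
So, apart from three exceptions, no nonabelian group has free building data for covers with prescribed branching, even over the line. This includes $S_4$ and $S_5$, whose simple covers can be parameterized: the spaces we construct involve several kinds of branch points at once.

The proof starts from the observation that a Hurwitz space ramifies over the space of branch divisors where two points with noncommuting monodromy collide. For all but twelve of the groups concerned, a graph on the conjugacy classes shows that this ramification makes the canonical class big. For those twelve we also need the divisors along which the eigensheaves of the cover jump. The only classification we use is the list of groups with at most seven conjugacy classes. Section \ref{prelim} contains the group theory, Section \ref{local} the estimates along divisors, and Section \ref{global} the global conclusions.

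\section{Preliminary Analysis}\label{prelim}

We write $D_{2m}$ for the dihedral group of order $2m$, and $C(x)$ for the centralizer of $x$.

\tpoint{Definition} A {\em coloring} of $G$ is a finite set of colors, with a noncentral conjugacy class assigned to each color. Different colors may have the same class. We require that the classes generate $G$, and that
\begin{equation}\label{dom}
\text{for each noncentral $x\in G$, the class of some color is disjoint from $C(x)$.}
\end{equation}
A {\em letter} is a color together with an element of its class, and a {\em word} is a finite sequence of letters. A {\em colored Hurwitz space} is a component of the moduli space of $G$-covers in which each branch point has a color matching its local monodromy. We write $n_c$ for the number of points of color $c$, and $n=\sum n_c$.

Braids act on words, the half twist acting by $(g,h)\mapsto(ghg^{-1},g)$ with the colors carried along. Let $\ell(g,h)$ be the length of the orbit of $(g,h)$ under the half twist. Then $\ell=1$ for equal letters, $\ell=2$ for distinct commuting letters, and $\ell\geq3$ otherwise. If the colors differ, $\ell$ is even. The full twist conjugates a word by its product.

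\tpoint{Lemma}\label{lift}{\em Let $\bar G$ be a quotient of $G$, with a coloring. Suppose each class of $\bar G$ that carries $k$ colors is the image of at least $k$ classes of $G$. If the $n_c$ are large multiples of $|G|$, then some Hurwitz space of $G$ maps dominantly and generically finitely to a colored Hurwitz space of $\bar G$ of type $(n_c)$.}

\begin{proof}
Distribute the classes of $G$ lying over each colored class among its colors, so that every color receives one. Form a tuple from blocks of $|G|$ equal elements, with $n_c$ entries of color $c$, using every element of these classes. It has product $1$ and generates $G$. On its Hurwitz space, divide each cover by the kernel of $G\to\bar G$. Both spaces have dimension $n-3$, and the branch points are unchanged.
\end{proof}

The next definition records the data from which we will build effective divisors. The number $\kappa(\g)$ will bound their order of vanishing when branch points with monodromy $\g$ collide.

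\tpoint{Definition}\label{weight} Let $V$ be an irreducible representation of $G$. A {\em logarithm} on $V$ assigns to each letter $g$ a traceless operator $A_g$ such that $\tilde g:=\exp(2\pi\ii A_g)$ is a scalar multiple of $g$. We require $A_g$ to be a polynomial in $g$, the polynomial depending only on the color. For a word $\g=(g_1,\dots,g_j)$ put
\[
m(\g)=\begin{cases}\tr(A_{g_1}+\dots+A_{g_j})^2&\text{if the $g_i$ commute,}\\
\min\{\tr A^2:\ \tr A=0,\ \exp(2\pi\ii A)=\tilde g_1\cdots\tilde g_j\}&\text{otherwise.}\end{cases}
\]
The second expression is a lower bound in both cases. Its minimum is attained when the eigenvalues of $A$ lie in a closed interval of length one.

A {\em weighting} consists of a vector $u_c$ in a Euclidean space for each color, and a finite list of representations with logarithms, each with a weight $w>0$. Writing $u_i$ for the vector of the color of $g_i$, put
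\[
E(\g)=|u_1+\dots+u_j|^2+\sum w\,m(\g),\qquad
\kappa(\g)=j-1+\frac12\Big(E(\g)-\sum_i E(g_i)\Big).
\]
Let $N_c$ be the value of $E$ on a single letter of color $c$. The weighting is {\em admissible} if all $N_c<2$, if $\sum\nu_cu_c=0$ for some $\nu_c>0$ with $\sum\nu_c=1$, and if for some $0<\eta\leq\frac12$:
\begin{itemize}
\item[(i)] $\kappa(g,h)>\max(2/\ell(g,h),\,2\eta)$ for all letters $g,h$;
\item[(ii)] $\kappa>1-\eta$ on words of length three, and $\kappa>1$ on those whose product commutes with each entry;
\item[(iii)] $\kappa>1$ on all longer words.
\end{itemize}
Note that $\kappa(g,g)=1+N_c$ and $\kappa(g,g,g)=2+3N_c$.

\tpoint{Definition} For nonabelian $G$, let $\Gamma$ be the graph on the noncentral conjugacy classes in which two classes are joined if no element of one commutes with an element of the other. (Its complement is a version of the commuting graph of \cite{hlm}.) Call $G$ {\em wild} if $\Gamma$ has a subgraph $K_{2,2}$ or $K_{1,4}$ that misses at least one vertex.

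\tpoint{Lemma}\label{graph}{\em The graph $\Gamma$ is connected and has no isolated vertex. If $G$ has at least eight conjugacy classes, it is wild.}

\begin{proof}
Fix a noncentral $g$. Let $U_0$ and $U_1$ be the sets of elements commuting with no conjugate of $g$, and with exactly one. Both consist of noncentral elements. On average an element commutes with one conjugate of $g$, and the identity commutes with more. Hence $U_0\neq\emptyset$ and
\begin{equation}\label{half}
2|U_0|+|U_1|\geq|G|.
\end{equation}
An element commuting with $y\in U_1$ fixes the unique conjugate of $g$ in $C(y)$, and so is not in $U_0$. Thus the $d$ classes in $U_0$ and the $t$ classes in $U_1\cup g^G$ span a subgraph $K_{d,t}$. By \eqref{half}, every component of $\Gamma$ accounts for at least half of $G$. None contains the identity, so there is only one.

Suppose $G$ has $k\geq8$ classes. We first show that $\Gamma$ has at least six vertices. Otherwise the center has order $z\geq3$, and the class equation gives $\frac34\leq1-z/|G|\leq5/(2z)$. So $z=3$ and $|G|\leq18$. Then $G=S_3\times\ZZ/3$, which has six noncentral classes.

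If $G$ is not wild, it follows that $dt\leq3$ for every $g$. Take $g$ with $\mu=|C(g)|$ minimal. Every class has at most $|G|/\mu$ elements, so \eqref{half} gives $\mu\leq2d+t\leq7$. All but $d\leq 3$ classes meet $C(g)$, so $\mu\geq5$. Since $C(g)$ has nontrivial center, it is cyclic of order $5$, $6$ or $7$. Its generators all have centralizer $C(g)$. If they fall into $t'$ classes, we again have $dt'\leq3$. For prime $\mu$ this gives $k\leq5$. For $\mu=6$ and $t'=2$ it gives $k\leq6+1$. For $\mu=6$ and $t'=1$, at most four classes meet $C(g)$, so $k\leq4+3$. Each case is a contradiction.
\end{proof}

\tpoint{Corollary}\label{list}{\em A nonabelian group of order greater than $8$ is wild or is one of
\[
D_{10},\ D_{14},\ D_{18},\ 3^2{:}2;\qquad D_{12},\ 3{:}4,\ S_4;\qquad A_4,\ SL_2(3);\qquad A_5;\qquad 5{:}4;\qquad 7{:}3.
\]}

Here $3{:}4$ is dicyclic, and the other groups written with a colon are Frobenius groups.

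\begin{proof}
By \cite{poland,vl}, the nonabelian groups with at most seven classes are $S_3$, $D_8$, $Q_8$, the twelve above, and the following thirteen, which are wild. In $3^2{:}4$, $D_{22}$, $13{:}3$, $7{:}6$, $13{:}4$ and $11{:}5$, the classes inside and outside the kernel span $K_{2,3}$, $K_{5,1}$, $K_{4,2}$, $K_{1,5}$, $K_{3,3}$ and $K_{2,4}$. In $PSL_2(7)$, $S_5$ and $A_6$, the self-centralizing subgroups of order $7$, $5$ and $5$ give $K_{2,3}$, $K_{1,5}$ and $K_{2,4}$. In the dihedral, semidihedral and quaternion groups of order $16$, the noncentral classes inside and outside $\ZZ/8$ span $K_{3,2}$. Finally, $3^2{:}Q_8$ has five noncentral classes, and the four of order $3$ or $4$ are mutually adjacent.
\end{proof}

\tpoint{Lemma}\label{wild}{\em Let $G$ be wild or equal to $7{:}3$. The coloring with one color for each noncentral class has an admissible weighting.}

\begin{proof}
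Condition \eqref{dom} holds by Lemma \ref{graph}. We use no representations, so that
\[
\kappa(\g)=j-1+\sum_{i<k}\langle u_i,u_k\rangle.
\]
Let $W$ be an irreducible, symmetric, nonnegative matrix indexed by the colors, with zero diagonal and largest eigenvalue greater than $1$. Subtract a small $\epsilon>0$ from every entry to get $W_\epsilon$. By Perron--Frobenius and continuity, the largest eigenvalue $\mu>1$ of $W_\epsilon$ has a positive eigenvector $\nu$. Choose the $u_c$ with Gram matrix $I-W_\epsilon/\mu$. Then
\[
\sum\nu_cu_c=0,\qquad 1<N_c<\tfrac65,\qquad \langle u_c,u_{c'}\rangle>-W_{cc'}.
\]
For $j\geq5$ we get $\kappa>\frac25j-1\geq1$. Condition (i) holds whenever $W_{cc'}=0$.

Suppose $G$ is wild. Starting from $K_{2,2}$ or $K_{1,4}$, attach the other vertices one at a time by single edges of $\Gamma$. The result is connected and has no triangles. Its largest eigenvalue exceeds that of the initial graph, which is $2$. Let $W$ be half its adjacency matrix, and $\eta=\frac14$. On an edge, $\kappa>\frac12$ and $\ell\geq4$. A word of length three has at most two pairs of entries with adjacent colors, and a word of length four has at most four. So $\kappa>1$ on these words.

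For $7{:}3$, let $a,b$ be the classes of order $3$ and $v,v'$ those of order $7$. Put $W_{av}=W_{av'}=0.58$ and $W_{bv}=W_{bv'}=0.41$, with all other pairs zero. The largest eigenvalue is $\sqrt{1.009}$. Take $\eta=\frac15$. On these four pairs of colors, $\kappa>0.42$ and $\ell=6$. A word of length three has $\kappa>1$ unless it consists of a letter of color $a$ and two letters of order $7$. In that case $\kappa>0.84$, and the product has order $3$, so does not commute with every entry. A word of length four has $\kappa>3-1.98$ if its colors are distinct, and $\kappa>4-2.32$ if not.
\end{proof}

The other eleven groups require representations. Most are handled by one device.

\tpoint{Lemma}\label{aux}{\em Call one color auxiliary and the others main. Suppose no nontrivial element of $G$ commutes with both a main and an auxiliary letter. Suppose given a weighting in which the main colors have $N_c=1$ and $\sum u_c=0$, while the auxiliary color has $u_c=0$ and $N_c=N\in(0,1)$. Assume that for some $0<\eta\leq\frac14$:
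\begin{itemize}
\item[(a)] $E\geq\max(4/\ell,4\eta)$ on pairs of distinct main letters;
\item[(b)] $E\geq1$ on triples of main letters, and on pairs of one main and one auxiliary letter;
\item[(c)] $E>N-2\eta$ on words of two main letters and one auxiliary letter, and $E>N$ on those with product $1$.
\end{itemize}
Then the coloring has an admissible weighting.}

\begin{proof}
Append a coordinate to each $u_c$, equal to $-\delta$ for the main colors and $1$ for the auxiliary one. For $\delta>0$ there is a positive relation among the new vectors. On a word with $j$ main and $k$ auxiliary letters, the new $\kappa$ is given in terms of the old $E$ by
\[
\frac j2+k\Big(1-\frac N2\Big)-1+\binom k2+\frac E2+\binom j2\delta^2-jk\delta.
\]
Only finitely many words need checking. So it suffices that the required inequalities hold at $\delta=0$, strictly if $k>0$. This is immediate for two equal letters, for $k\geq2$, and for $j+k\geq4$. The other cases are (a)--(c), since $\ell\geq4$ for a main and an auxiliary letter.
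\end{proof}

\tpoint{Proposition}\label{exist}{\em Every nonabelian group of order greater than $8$ has a quotient with a coloring that satisfies the hypothesis of Lemma \ref{lift} and has an admissible weighting.}

\begin{proof}
By Corollary \ref{list} and Lemma \ref{wild}, five cases remain. In the first four we verify the hypotheses of Lemma \ref{aux}. Unspecified vectors $u_c$ are zero, and $p$ denotes the product of a word.

\smallskip
{\em The groups $D_{10},D_{14},D_{18},3^2{:}2$.} Write $|G|=2q$. The main color is the class of reflections $\tau$. The auxiliary color is the class of a rotation $\sigma$ of prime order $b$. Use all $(q-1)/2$ two-dimensional irreducible representations, each with weight $16/(q-1)$. Put $A_\tau=-\tau/4$. Let $A_\sigma$ have eigenvalues in $(-\frac14,\frac14)$, with $\tilde\sigma=\pm\sigma$. Then
\[
N=\frac{q(1-b^{-2})}{3(q-1)}\leq\frac25.
\]
For two reflections whose product has order $o>1$, we have $\ell=o$ and
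\[
E=\frac{16}{q-1}\bigg(\frac qo\sum_{k=0}^{o-1}\Big(\frac ko-\frac12\Big)^2-\frac14\bigg)=\frac{4(q-3+2q/o^2)}{3(q-1)}.
\]
For $(q,o)=(5,5),(7,7),(9,3),(9,9)$ this is $\frac45,\frac{20}{21},\frac43,\frac{28}{27}$. So (a) holds with $\eta=\frac15$. In (b), $p$ is a reflection, so each $m\geq\frac18$ and $E\geq1$. In (c), if $p\neq1$ then $p$ is not scalar in some representation, so $E>0$. If $p=1$, take a representation with $\tilde\sigma=\sigma$; one exists for each of the four groups. There the lifted product is $-1$, so $m=\frac12$ and $E\geq1$.

\smallskip
{\em The groups $D_{12},3{:}4,S_4$.} Each has quotient $S_3$, with two classes over the transpositions. Give the transpositions two main colors $\pm$, with $u_\pm=\pm\frac12$, and let the $3$-cycles be auxiliary. Use the standard representation twice. With weight $4$, take $A_\tau=-\tau/4$ for both colors. With weight $2$, take $A_\tau=\mp\tau/4$ for the color $\pm$. In both, let $A_\sigma$ have eigenvalues $\pm\frac16$, with $\tilde\sigma=-\sigma$. Then $N=\frac13$.

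Distinct letters of one color have $(E,\ell)=(\frac43,3)$. Letters of different colors have $(E,\ell)=(2,2)$ if they commute, and $(\frac23,6)$ if not. So (a) holds with $\eta=\frac16$. In (b), $E\geq\frac14+\frac34$. In (c), $E\geq1$ if the main colors agree. If they differ, the two lifted products are negatives of each other. Then $E=8a^2+4(\frac12-a)^2\geq\frac23$ for some $a$.

\smallskip
{\em The groups $A_4,SL_2(3)$.} Use the quotient $A_4$. The two classes of $3$-cycles are main colors $\pm$, with $u_\pm=\pm\frac13$, and the involutions $v$ are auxiliary. Use the three-dimensional representation twice, with weights $1$ and $3$, and put $\zeta=e^{2\pi\ii/3}$. For a $3$-cycle $g$, let $A_g$ have eigenvalues $0,\pm\frac13$. Take $\tilde g=g$, except that $\tilde g=\zeta g$ for the color $-$ in the copy of weight $3$. In both copies let $A_v$ have eigenvalues $\frac13,-\frac16,-\frac16$, with $\tilde v=\zeta v$. Then $N=\frac23$. The minimum in Definition \ref{weight} is $\frac29$ if $p$ is a $3$-cycle. It is $\frac12$, $\frac16$, $\frac23$ for the lifted products $v$, $\zeta^{\pm1}v$, $\zeta^{\pm1}$.

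Distinct letters of one main color have $E=\frac43$ and $\ell\geq3$. Letters of different main colors have $E=2$ if they commute; otherwise $E=\frac12+\frac36=1$ and $\ell\geq4$. Take $\eta=\frac15$. In (b), either all three letters have one color and $E\geq1$, or $p$ is a $3$-cycle and $E\geq\frac19+\frac89$. In (c), $E\geq\frac43$ if the main colors agree. If they differ, the lifted products are $\zeta p$ and $\zeta^2p$. Then $E=\frac83$ for $p=1$, and $E=\frac23$ otherwise.

\smallskip
{\em The group $A_5$.} The involutions $\tau$ are main and the $3$-cycles $\sigma$ auxiliary. Use the four-dimensional representation with weight $4$. Put $A_\tau=-\tau/4$, and let $A_\sigma$ have eigenvalues $0,0,\pm\frac13$, with $\tilde\sigma=\sigma$. Then $N=\frac89$. Four times the minimum in Definition \ref{weight} is as follows:
\[
\begin{array}{c|cccc}
\text{order of }p&1&2&3&5\\\hline
\text{lifted product }-p&4&2&20/9&4/5\\
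\text{lifted product }\pm\ii p&3&1&11/9&7/5
\end{array}
\]
For two involutions, $\ell$ is the order of $p$. The first row gives (a) and (c) with $\eta=\frac15$, and the second gives (b).

\smallskip
{\em The group $5{:}4$.} Here we check admissibility directly. The colors are one class $a$ of order $4$ and the class $v$ of order $5$. Use the four-dimensional representation with weight $3$. Let $A_a$ have eigenvalues $\pm\frac18,\pm\frac38$, and $A_v$ eigenvalues $\pm\frac1{10},\pm\frac3{10}$. Put $u_a=-\frac14-\delta$ and $u_v=\frac45$. At $\delta=0$ we have $N_a=1$ and $N_v=1.24$. A word with $j$ letters of color $a$ and $k$ of color $v$ then has
\[
\kappa=\tfrac j2+0.38k-1+\tfrac12\big(\tfrac{4k}5-\tfrac j4\big)^2+\tfrac32m.
\]
If $j$ is odd, $p$ has order $4$ and $m\geq\frac5{16}$. If $j\equiv2\pmod4$, $p$ has order $2$ and $m\geq\frac14$. Substituting gives $\kappa>1$ for $j+k\geq2$, with three exceptions. For $(j,k)=(2,0)$ and distinct letters, $\kappa\geq\frac12$ and $\ell=4$. For $(1,1)$, $\kappa\geq\frac12$ and $\ell=8$. For $(2,1)$, $\kappa\geq\frac45$ and $p$ does not commute with the entry of order $5$. A small $\delta>0$ increases $\kappa$ on words of type $(2,0)$, and gives an admissible weighting with $\eta=0.24$.
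\end{proof}

\section{Local Analysis}\label{local}

We first study the eigensheaves of a cover. Fix an irreducible representation $V$ of dimension $r$ with a logarithm. Take distinct points $x_1,\dots,x_k\in\CC$ and a word $(g_1,\dots,g_k)$, and put $t_i=\tr A_{g_i}^2$. Let $L$ be the module of multivalued algebraic functions $y(x)$ with values in $V$ and monodromy $(\tilde g_i)$, regular away from the $x_i$, such that $(x-x_i)^{-A_{g_i}}y$ is holomorphic at $x_i$. It is free of rank $r$ over $\CC[x]$. Fix an eigenbasis $v_1,\dots,v_r$ for $\tilde g_1\cdots\tilde g_k$, and write elements of $V$ as rows. The following is Plemelj's classical normal form.

\tpoint{Lemma}\label{basis}{\em There are a basis $y_1,\dots,y_r$ of $L$ and a traceless rational matrix $\beta=\operatorname{diag}(\beta_l)$ such that $y_l=O(x^{\beta_l})$ at infinity, and the matrix with rows $y_l$ has the form
\[
F=(I+O(1/x))\,x^\beta.
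\]
Moreover $\det F=1$ and $\tr\beta^2\geq m(g_1,\dots,g_k)$.}

\begin{proof}
Expand at infinity in monomials $v_lx^b$, ordered first by $b$ and then by $l$. Each $v_l$ occurs in the leading monomial of some element of $L$, since $L\otimes\CC(x)$ is dense in the space of formal expansions. The leading exponents are bounded below, since a bundle on $\PP^1$ has no nonzero sections vanishing to high order at a point. So the leading monomials are the $v_lx^{\beta_l+j}$ with $j\in\ZZ_{\geq0}$. Take $y_l$ with leading term $v_lx^{\beta_l}$, and remove all other leading monomials from it by subtraction. These elements form a basis of the stated shape.

The function $\det F$ is a polynomial without zeros, so $\det F=1$ and $\tr\beta=0$. Also $\exp(2\pi\ii\beta)=\tilde g_1\cdots\tilde g_k$. If the $g_i$ commute, $L$ splits into modules of rank one, and the $\beta_l$ are the eigenvalues of $\sum A_{g_i}$.
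\end{proof}

Now suppose the $g_i$ generate $G$. Let the points move, and let $\mathcal H$ be the connected finite \'etale cover of their ordered configuration space determined by the word. On a dense open subset of $\mathcal H$, the matrix $\beta$ is constant and $F$ varies algebraically. Inspecting poles gives
\begin{equation}\label{fuchs}
\partial_xF\cdot F^{-1}=R(x)=\sum_i\frac{R_i}{x-x_i},\qquad
\partial_{x_i}F\cdot F^{-1}=-\frac{R_i}{x-x_i},
\end{equation}
where $\tr R_i^2=t_i$ and $\sum R_i=\beta$. The compatibility conditions for \eqref{fuchs} are Schlesinger's equations. They imply \cite{jmu} that the rational form
\[
\omega=\sum_{i<j}\tr(R_iR_j)\,d\log(x_i-x_j)
\]
is closed. The next lemma is a genus zero form of a bound of Bolibruch and Landesman--Litt \cite[Theorem 1.3.4]{ll}.

\tpoint{Lemma}\label{gap}{\em At the general point of $\mathcal H$, the $\beta_l$ arranged in increasing order have consecutive differences at most $1$. In particular, $\tr\beta^2\leq r^3$.}

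\begin{proof}
We have $\partial_{x_i}y_l=O(x^{\beta_l})$. By \eqref{fuchs}, the $(l,l')$ entry of $R_i$ vanishes if $\beta_{l'}>\beta_l+1$. A larger gap would make every $R_i$ block triangular, contrary to the irreducibility of $V$.
\end{proof}

We need lower bounds for the residues of $\omega$. They follow from a formula that goes back to Widom and Malgrange \cite{widom,malgrange}. The symbol $\oint$ includes the factor $1/2\pi\ii$.

\tpoint{Lemma}\label{toep}{\em Let $M(x,s)$ be an invertible matrix, holomorphic for $x$ near a circle and $s$ near $0$. Suppose that $M=\Phi_-^{-1}\Phi_+$ for $s\neq0$, with $\Phi_+$ and $\Phi_-$ holomorphic and invertible on the closed inside and outside of the circle in $\PP^1$. Then
\[
f(s)=\oint\tr\big(\Phi_+^{-1}\partial_x\Phi_+\cdot M^{-1}\partial_sM\big)\,dx
\]
has nonnegative residue at $s=0$.}

\begin{proof}
Let $\Pi$ be the Cauchy projection onto functions holomorphic inside the circle. The Toeplitz operators $T=\Pi M$ form a holomorphic Fredholm family, with inverse $\Phi_+^{-1}\Pi\Phi_-$ for $s\neq0$. Since $\Pi\Phi_-\Pi=\Pi\Phi_-$,
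\[
T^{-1}\partial_sT=\Pi M^{-1}\partial_sM+\Phi_+^{-1}[\Pi,\Phi_+]M^{-1}\partial_sM.
\]
The first term is holomorphic at $s=0$. The commutator has the smooth kernel $(\Phi_+(x')-\Phi_+(x))/(x'-x)$, so the second term has trace $f(s)$. By the Gohberg--Sigal theorem \cite{gs}, the trace of $\oint T^{-1}\partial_sT\,ds$ is the multiplicity of $0$ as a characteristic value of $T$. This is a nonnegative integer.
\end{proof}

Part (i) below is the Miwa--Malgrange theorem that the tau function has no poles. Part (ii) is an inequality in the spirit of Jimbo's asymptotic formula \cite{jimbo}, valid without genericity assumptions on the monodromy.

\tpoint{Proposition}\label{res}{\em
\begin{itemize}
\item[(i)] The residue of $\omega$ along every prime divisor of $\mathcal H$ is nonnegative.
\item[(ii)] Let $x_i=qz_i$ for $i\in S$, with the $z_i$ and the other $x_j$ fixed and general. Let $\g$ be the word of the colliding points. The residue of $\omega$ at $q=0$, per turn of $q$, is at least $\frac12\big(m(\g)-\sum_{i\in S}t_i\big)$.
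\end{itemize}}

\begin{proof}
For (i), move a single point $x_i=x_i^0+s$ transversally to the divisor. For (ii), put $q=s^e$ with $e$ sufficiently divisible. Draw a small circle around the moving points. Outside it, the bundle defined by $L$ and by the frame $x^\beta$ at infinity does not depend on $s$. Choose a frame $F_{\rm out}$ for it. Inside, use the frame
\[
F_{\rm in}=\big((x-x_i)^{A_{g_i}}\big)^{\mathsf T}\ \text{ in case (i)},\qquad
F_{\rm in}=q^{\gamma}F_S(x/q)\ \text{ in case (ii)}.
\]
Here $F_S$ and $\gamma$ are the matrices given by Lemma \ref{basis} for the points $z_i$ and the word $\g$. Near the circle, $F_{\rm in}$ is holomorphic at $s=0$ and has determinant $1$. In case (ii), its $l$th row at $s=0$ is homogeneous of degree $\gamma_l$ in $x$.

For $s\neq0$ write $F=\Phi_+F_{\rm in}=\Phi_-F_{\rm out}$. Lemma \ref{toep} applies to $M=F_{\rm out}F_{\rm in}^{-1}$. With $B=\partial_xF_{\rm in}\cdot F_{\rm in}^{-1}$, the matrix $R(x)$ is conjugate to $\Phi_+^{-1}\partial_x\Phi_++B$.

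In case (i), $M^{-1}\partial_sM=B$ and $\oint\tr B^2\,dx=0$. Hence
\[
\omega=\Big(\tfrac12\oint\tr R(x)^2\,dx\Big)ds=f(s)\,ds.
\]
In case (ii), $M^{-1}q\partial_qM=xB-\gamma$. Hence
\[
\omega=\tfrac12\Big(\oint x\tr R(x)^2\,dx-\sum_{S}t_i\Big)\frac{dq}q
=\tfrac12\Big(\oint x\tr B^2\,dx-\sum_{S}t_i\Big)\frac{dq}q+f(s)\,ds.
\]
At $s=0$ we have $B=\gamma/x$, and $\tr\gamma^2\geq m(\g)$.
\end{proof}

We turn to the vanishing needed for a pluricanonical form to be regular on a smooth model. Let $H$ be a colored Hurwitz space with $n\geq5$. Ordering the branch points gives a connected finite \'etale cover $H^o\to M_{0,n}$, with $H=H^o/\Sigma$ for a group $\Sigma$ of permutations. Let $\Hb$ be the normalization of $\Mb$ in $H^o$. It has abelian quotient singularities, and locally has one boundary branch over each branch of the boundary $\Delta=\sum\Delta_S$ of $\Mb$.

A boundary divisor $D\subset\Hb$ determines a {\em cluster} $S$ of colliding points, with $2\leq|S|\leq n/2$. It also determines their word $\g_D$, up to braiding and conjugation. Let $\Delta_D$ be the part of the pullback of $\Delta$ supported on $D$.

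Choose a smooth projective model $\tilde H$ of $H$ that maps to $\Mb/\Sigma$. Let $Z\subset\tilde H$ be a prime divisor, with local equation $s$ at a general point. As $s\to0$, the ordered branch points tend to a stable curve $P$. The monodromy around $Z$ acts on $P$ by an automorphism $\sigma$. Each node of $P$ has a cluster $S$ and a boundary divisor $D(S)$. Its smoothing parameter has order $\lambda_S\in\mathbb Q_{>0}$ in $s$. Let $a(Z)-1$ be the order along $Z$ of a local generator of $K_{\Mb}+\Delta$, viewed as a multivalued top form on $\tilde H$.

\tpoint{Proposition}\label{disc}{\em Fix $\alpha>0$ and $0<\eta\leq\frac12$. Suppose the numbers $\kappa_D\geq\alpha|S|-1$ satisfy the inequalities that Definition \ref{weight}(i)--(iii) imposes on $\kappa(\g_D)$. Suppose also that $\kappa_D>2$ when $\g_D$ consists of three equal letters. If all $n_c$ are large in terms of $\alpha$ and $\eta$, then for every $Z$,
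\begin{equation}\label{goal}
a(Z)+\sum_S\kappa_{D(S)}\lambda_S\geq1.
\end{equation}}

\begin{proof}
We bound $a(Z)$ by the age of $\sigma$, as in the Reid--Tai method of \cite{hm}. Take a local basis of logarithmic $1$-forms on $\Mb$ on which $\sigma$ acts by $e^{2\pi\ii\theta_j}$, with $0\leq\theta_j<1$. Each pulls back to $s^{\theta_j}$ times a logarithmic form on $(\tilde H,Z)$. So $a(Z)\geq\sum\theta_j$, the {\em age}.

The logarithmic cotangent space at $P$ is an extension of the permutation representation on the nodes by the quadratic differentials on the components with simple poles at the special points. This has two consequences.
\begin{itemize}
\item[(A)] An orbit of $k$ disjoint branches of $P$, each with $j$ marked points, contributes at least $(j-1)(k-1)/2$ to the age.
\item[(B)] Suppose $\sigma$ acts on a component by $z\mapsto e^{2\pi\ii\theta}z$, with order $\rho\geq2$ and $b$ free orbits of special points. The contribution of this component is at least $b(\rho-1)/2-1$. It equals $b(\rho-1)/2$ if $0$ and $\infty$ are special, and $b(\rho-1)/2-\{\theta\}$ if only $\infty$ is.
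\end{itemize}
For (B), use the basis $z^j(dz/z)^2/\prod_{i\leq b}(z^\rho-c_i)$ with $1\leq j<\rho b$. The first element is omitted if $0$ is not special, and the last if $\infty$ is not.

Call a component central if each branch attached to it has at most $n/2$ marked points. There is one such component, or two adjacent ones. If $\sigma$ exchanges two, the age is at least $(n-4)/4$. So we may assume $\sigma$ preserves a central component $P_0$, and that the age is less than $1$. By (B), every preserved component with $\rho\geq2$ then has $\rho\leq4$ and $\rho b\leq6$.

Suppose $\sigma$ is nontrivial on $P_0$. By (A), at most $12$ marked points lie at or beyond the points of $P_0$ that it moves. So one of its two fixed points is a node whose cluster has $|S|\geq n/2-6$. The rotations on both sides have order at most $4$, so $\lambda_S\geq\frac1{12}$. This gives \eqref{goal} for large $n$.

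Now suppose $\sigma$ is trivial on $P_0$. If $P=P_0$, the generator of $K_{\Mb}+\Delta$ is a single-valued regular form, and $a(Z)\geq1$. Otherwise consider a branch attached to $P_0$, with cluster $S$, and write $\kappa=\kappa_{D(S)}$ and $\lambda=\lambda_S$. Put its node at $z=\infty$ on its first component. Then $\theta\equiv-\lambda\pmod1$, so $\lambda$ has denominator $\rho$. The last contribution in (B) becomes $b(\rho-1)/2-1+\{\lambda\}$.

Let $|S|\geq4$, so that $\kappa\lambda>1/\rho$. If $\rho=1$ we are done. If $z=0$ is special, the left side of \eqref{goal} is at least $(\rho-1)/2+1/\rho\geq1$. If not, it is at least
\[
b(\rho-1)/2-1+2/\rho,
\]
plus $(\rho-1)/2$ if a free orbit consists of nodes. This is at least $1$ when there is such an orbit or $b\geq2$. In the remaining case $b=1$ and $\rho=|S|\geq4$, and it is again at least $1$.

So we may assume that every branch attached to $P_0$ has two or three marked points. Each contributes at least $\min(\eta,\frac16)$, so we may assume there are boundedly many. Then every color occurs among the marked points on $P_0$. The monodromy around $Z$ is a braid supported in small discs around the clusters. It conjugates the monodromy tuple by some $x\in G$, because the loop is closed in $H$. This $x$ commutes with a letter of each color, and so is central by \eqref{dom}. Thus the braid fixes the word of each branch. Choose one branch.

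If $|S|=2$, the braid is $2\lambda$ half twists. So $\ell$ divides $2\lambda$, and $\kappa\lambda>1$. If $|S|=3$ and $S$ contains a smaller cluster $S'$, then $\lambda\geq1$ and $\lambda_{S'}\geq\frac12$. The two nodes contribute more than $(1-\eta)+\eta$.

Finally, let $S$ consist of three points on one component. The braid is a rotation through $\lambda$ turns, $\rho\leq3$, and the component has age $\{\lambda\}$. If $\lambda=\frac13$, the braid is conjugate to the product of the two standard half twists, which fixes only words of equal letters. So $\kappa>2$. If $\lambda=\frac12$ or $1$, the full twist fixes the word, so $\kappa>1$. Otherwise $\lambda=\frac23$ or $\lambda\geq\frac43$, and $\kappa>\frac12$. In every case $\{\lambda\}+\kappa\lambda\geq1$.
\end{proof}

\section{Global Analysis}\label{global}

We now assemble the residues into a relation among divisor classes. A different tau function was used in this way by Kokotov, Korotkin and Zograf \cite{kkz} to compute the Hodge class. We omit pullbacks from $\Mb$ from the notation. Put $\psi=\sum\psi_i$, a big class. Recall the standard relations $K_{\Mb}+\Delta=\psi-\Delta$ and
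\begin{equation}\label{psi}
\psi_n=\sum_{\substack{1,2\in S\\ n\notin S}}\Delta_S,\qquad
\psi_i+\psi_n=\sum_{\substack{i\in S\\ n\notin S}}\Delta_S,\qquad
\psi_i=\sum_{S\ni i}\frac{(n-|S|)(n-|S|-1)}{(n-1)(n-2)}\Delta_S.
\end{equation}
In these sums $2\leq|S|\leq n-2$, and in the second $i\neq n$.

\tpoint{Proposition}\label{class}{\em Fix an admissible weighting. There is $\alpha>0$ with the following property. Given $\epsilon>0$ and $J$, if $n$ is large and $(n_c/n)$ is close to $(\nu_c)$, then on $\Hb$ there is a numerical equivalence
\[
K_{\Mb}+\Delta\equiv\tfrac1n\psi+\Theta+\sum_D\kappa_D\Delta_D.
\]
Here $\Theta$ is an effective $\mathbb R$-divisor, $\kappa_D\geq\alpha|S|-1$ for all $D$, and $\kappa_D\geq\kappa(\g_D)-\epsilon$ for $|S|\leq J$.}

\begin{proof}
Take one representation from the weighting. Put $x_n=\infty$ and apply Section \ref{local} to the other points. Let
\[
h=\sum_{i<j<n}\tr(R_iR_j)=\tfrac12\Big(\tr\beta^2-\sum_{i<n}t_i\Big).
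\]
The form $\omega-h\,d\log(x_1-x_2)$ is invariant under infinitesimal affine transformations and vanishes along their orbits. So its average over the sheets of $\mathcal H\to H^o\times\operatorname{Aff}(\CC)$ descends to a closed rational form on $H^o$.

The residue divisor of a closed rational $1$-form on a smooth projective variety is numerically trivial. Apply this on a resolution, and push forward to the $\mathbb Q$-factorial variety $\Hb$. Proposition \ref{res} and the first two relations in \eqref{psi} give
\begin{equation}\label{tau}
\sum_{i<n}t_i\psi_i+(\tr\beta^2)\psi_n\equiv\Theta'+\sum_Dc_D\Delta_D.
\end{equation}
Here $\Theta'$ is effective, all $c_D\geq0$, and $c_D\geq m(\g_D)$ if $n\notin S$.

Average \eqref{tau} over the $n$ choices of the point at infinity. By Lemma \ref{gap}, the coefficient of $\psi_i$ becomes $t_i+O(1/n)$. That of $\Delta_D$ becomes at least $(1-|S|/n)\,m(\g_D)$.

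Next let $u_i'=u_i-\frac1n\sum_ju_j$, which is close to $u_i$ and satisfies $\sum u_i'=0$. The same computation with the form $\sum\langle u_i',u_j'\rangle\,d\log(x_i-x_j)$ gives
\[
\sum_i|u_i'|^2\psi_i\equiv\sum_D\Big|\sum_{i\in S}u_i'\Big|^2\Delta_D.
\]
Add the averaged relations to this one with their weights. Writing $N_i$ for $N_c$ at a point of color $c$, we obtain
\[
\psi-\Delta\equiv\tfrac1n\psi+\Theta+\sum_i\big(1-\tfrac12N_i+o(1)\big)\psi_i+\sum_D\big(\tfrac12E_D-1\big)\Delta_D.
\]
Here $E_D\geq0$ for all $D$, and $E_D\geq E(\g_D)-o(1)$ for $|S|\leq J$. Expand the third term by the last relation in \eqref{psi}. The fraction there tends to $1$ for $|S|\leq J$, and is at least $\frac15$ for $|S|\leq n/2$ and large $n$. The claim follows with $\alpha=\frac1{10}\min_c(1-\frac12N_c)$.
\end{proof}

\tpoint{Corollary}\label{gt}{\em Given an admissible weighting, every colored Hurwitz space with $n$ large and $(n_c/n)$ close to $(\nu_c)$ is of general type.}

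\begin{proof}
Take $J\geq3$ with $\alpha J>2$. For small $\epsilon$, the $\kappa_D$ of Proposition \ref{class} satisfy the hypotheses of Proposition \ref{disc}. Let $H'$ be the normalization of $\tilde H$ in $H^o$; it maps to $\Hb$. On $H'$, the pullback of $K_{\tilde H}$ is numerically the sum of $\frac1n\psi+\Theta$ and a divisor whose order above $Z$, measured in $s$, is
\[
a(Z)-1+\sum_S\kappa_{D(S)}\lambda_S\geq0.
\]
So this pullback is big. Since $H'\to\tilde H$ is finite, $K_{\tilde H}$ is big.
\end{proof}

It remains to parameterize the covers with the three exceptional groups.

\tpoint{Proposition}\label{s3}{\em Every Hurwitz space of $S_3$ is unirational.}

\begin{proof}
Suppose there are $2h+2$ transpositions and $k$ three-cycles. Let $Y$ be a general cover in the Hurwitz space.

First let $k\leq h$. The trace-zero sheaf of the associated triple cover is $\Oh(-a)\oplus\Oh(-b)$, with $a\leq b$ and $a+b=h+1+k$. Over the affine line it is the module $L$ of Section \ref{local} for the standard representation, up to a factor $\prod(x-x_i)^{c_i}$. Taking $\infty$ unramified, Lemma \ref{gap} gives $b\leq a+1$. By \cite{miranda}, the triple cover is given by a binary cubic whose coefficients have degrees $2a-b$, $a$, $b$, $2b-a$. All these degrees are at least $k-1$, so the values of the cubic at $k$ distinct points can be prescribed.

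Choose $k$ points, the cube of a nonzero linear form at each, and a cubic taking these values. These choices form an affine bundle over an irreducible rational variety. Consider the open subset where the discriminant vanishes to order exactly two at the chosen points and has only simple zeros elsewhere. It parameterizes smooth covers of the given type, and includes the general one.

Now let $k>h$. Write $C=Y/A_3$ as $y^2=f(x)$ with $\deg f=2h+1$, and let $\iota$ be its involution. Then $Y$ is obtained by extracting the cube root of a function with divisor $D-\iota D-3D'$. Here $D$ consists of one point over each of the $k$ three-cycle points. Since $D+\iota D\sim2k\infty$, the class $\xi=[D-k\infty-D']$ satisfies
\[
3\xi=[D-k\infty],\qquad 2\xi=[D'].
\]
Conversely, $(C,D,\xi)$ with $3\xi=[D-k\infty]$ determines an $S_3$-cover by these formulas, provided $D$ is reduced and disjoint from $\iota D$.

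For general $Y$ the divisor $D$ is general on $C$, hence nonspecial. Such triples form an open subset of a projective bundle over an open subset of the family of Jacobians $\{(f,\xi)\}$. That family is dominated by the space of $f$ together with $h$ points of $C$. This last space is rational, since one can choose the points first and then interpolate $f$.
\end{proof}

\tpoint{Proposition}\label{eight}{\em Every Hurwitz space of $D_8$ or $Q_8$ is unirational.}

\begin{proof}
Let $z$ be the central involution, and let $\{g_i,g_iz\}$ for $i=1,2,3$ be the noncentral classes. Take $\infty$ unramified. Let $f_i$ be the monic polynomial vanishing simply at the branch points of the $i$th class. The degrees $n_i$ have the same parity, and at most one is zero. Put $d=\sum n_i$ and $d_i=(d-n_i)/2$. Below, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.

Identify $Y/\langle z\rangle$ equivariantly with the normalization of the curve
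\[
y_i^2=-f_jf_k,\qquad y_1y_2y_3=\ii f_1f_2f_3.
\]
Over a root $t$ of $f_i$ it has two points, distinguished by $y_i$. Exactly one lies under the points of $Y$ with local monodromy $g_i$. So the cover selects a square root $r(t)$ of $-f_j(t)f_k(t)$.

Two $G$-covers over this curve differ by a quadratic twist. If their square roots and central branch points agree, the twist is unramified, hence trivial. The spaces involved are finite \'etale over the same configuration space, and the central branch points vary freely. So it suffices to show that each component of the space $\mathcal M$ of pairs $(f,r)$ is unirational.

For $e\geq0$, let $\mathcal S_e$ be the space of $f$ together with sections $a_i\in H^0(\Oh(d_i-e))$, having no common zero, such that
\[
f_1a_1^2+f_2a_2^2+f_3a_3^2=0.
\]
No $a_i$ is identically zero, since $f_jf_k$ is not a square. At a root $t$ of $f_i$, neither $a_j$ nor $a_k$ vanishes, since otherwise all three would. So $r(t)=f_j(t)a_j(t)/a_k(t)$ defines a map $\mathcal S_e\to\mathcal M$.

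Let $\mathcal K$ be the kernel of $(a_i^2):\bigoplus\Oh(n_i)\to\Oh(d-2e)$. The nowhere vanishing section $f$ makes it an extension of $\Oh(2e)$ by $\Oh$. Thus $H^1(\mathcal K(-1))=0$ and $h^0(\mathcal K(-1))=2e$. Hence $\mathcal S_e$, if nonempty, is open in an affine bundle of rank $2e$ over an open subset of the quadric $\sum a_i(\infty)^2=0$. It is therefore irreducible and rational, of dimension $d+2-e$. Since the $a_i$ can be scaled together, a general $f$ does not come from $\mathcal S_e$ with $e\geq2$.

Now take a general point $(f,r)$ of any component of $\mathcal M$. As in the lattice proof of Legendre's theorem on conics, let $\Lambda\subset\bigoplus\Oh(d_i)$ be the subsheaf defined by the $d$ conditions $f_j(t)a_j(t)=r(t)a_k(t)$. It has degree zero. The quadratic form $\sum f_ia_i^2/(f_1f_2f_3)$ takes values in $\Oh$ on $\Lambda$, and so is everywhere nondegenerate. Thus $\Lambda\cong\Oh(e)\oplus\Oh\oplus\Oh(-e)$ for some $e\geq0$.

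If $e>0$, the summand $\Oh(e)$ is isotropic. Its saturation in $\bigoplus\Oh(d_i)$ gives a point of $\mathcal S_{e'}$ with $e'\geq e$. So $e'=e=1$, and this point maps to $(f,r)$. If $e=0$, the isotropic sections of $\Lambda$, up to scalars, form a conic. A general one vanishes nowhere in $\bigoplus\Oh(d_i)$, because the inclusion has a one-dimensional kernel on the fiber at each root. It gives a point of $\mathcal S_0$ over $(f,r)$. Thus each component of $\mathcal M$ is dominated by $\mathcal S_0$ or $\mathcal S_1$.
\end{proof}

Putting these results together, we obtain the classification.

\tpoint{Main Theorem}\label{main}{\em Let $G$ be a finite group.
\begin{itemize}
\item[(i)] If $G$ is abelian, $S_3$, $D_8$ or $Q_8$, then every Hurwitz space of $G$ is unirational.
\item[(ii)] Otherwise, $G$ has Hurwitz spaces of general type of arbitrarily large dimension.
\item[(iii)] Suppose $G$ is nonabelian with at least eight conjugacy classes, and let $I$ be its set of noncentral classes. There is a nonempty open cone in $\mathbb R_{>0}^I$ such that every Hurwitz space whose type $(n_c)_{c\in I}$ lies in the cone, with $n$ sufficiently large, is of general type.
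\end{itemize}}

\begin{proof}
An abelian cover is determined by its branch points and their monodromy elements. Together with Propositions \ref{s3} and \ref{eight}, this proves (i). For (ii), take the quotient and the weighting given by Proposition \ref{exist}. Choose large multiples $n_c$ of $|G|$ with $(n_c/n)$ close to $(\nu_c)$. By Lemma \ref{lift} and Corollary \ref{gt}, some Hurwitz space of $G$ is generically finite over a variety of general type of the same dimension $n-3$, and so is itself of general type. Part (iii) follows from Lemmas \ref{graph} and \ref{wild} and Corollary \ref{gt}.
\end{proof}

\bpoint{Closing remarks} The theorem classifies groups. It does not list the unirational ramification types of a given group, and we have not estimated the least $n$ in part (ii). The graphs $K_{2,2}$ and $K_{1,4}$ of Section \ref{prelim} are the extended Dynkin diagrams $\tilde A_3$ and $\tilde D_4$. This suggests that the finer classification is governed by root systems, as happens for Nichols algebras over nonabelian groups \cite{hv}. We also do not know whether all the spaces in part (i) are rational.

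\end{document}
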